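\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bT{{\mathbb T}}
\newcommand\cE{{\mathscr E}}
\newcommand\cF{{\mathscr F}}
\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\ka{\kappa}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Weyl asymptotics for rough weights]{The optimal exponent in Weyl's law for Laplacians with rough weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal exponent of the remainder in Weyl's law for weighted Laplacians on closed $d$-dimensional manifolds when the weight has H\"older or Sobolev smoothness $\al\in(0,1)$. Up to logarithms, the remainder has order $\la^{d-\min\{1,2\al\}}$ for $d\ge3$ and $\la^{2-\min\{1,4\al/3\}}$ for $d=2$. The classical bound $O(\la^{d-1})$ holds for $\al>1/2$ and $\al>3/4$ respectively, and it can fail below these values. As an application, we read off the Sobolev exponent of a layered weight from the spectrum.
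\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the eigenvalue asymptotics of weighted Laplacians whose weight has less than one derivative. Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d\ge2$, let $\phi\in L_\infty(M)$ be real-valued, and consider the expression
\[
   T_\phi u=-e^{-2\phi}\dv\bigl(e^{2\phi}\nabla u\bigr).
\]
More precisely, $T_\phi$ is the self-adjoint operator in $L_2(M,e^{2\phi}dx)$ generated by the form $\int e^{2\phi}|\nabla u|^2$ on $W_2^1(M)$. After a conformal change of the metric, this class covers the acoustic equation with a smooth speed of sound and an arbitrary impedance. For smooth $\phi$, the operator $T_\phi$ is unitarily equivalent to $-\Delta+q$ with
\begin{equation}\label{eq:q}
   q=\Delta\phi+|\nabla\phi|^2 .
\end{equation}
If $\phi$ has only $\al<1$ derivatives, then $q$ has formal smoothness $\al-2$ and in general is not even a distribution.

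The spectrum of $T_\phi$ is discrete. We let $N_\phi(\la)$ be the number of eigenvalues not exceeding $\la^2$ and put
\[
   R_\phi(\la):=N_\phi(\la)-(2\pi)^{-d}v_d\operatorname{vol}(M)\,\la^d,
\]
where $v_d$ is the volume of the unit ball. For smooth $\phi$, the theorem of Avakumovi\'c, Levitan and H\"ormander (see \cite{Ho1}) gives $R_\phi(\la)=O(\la^{d-1})$, and this is best possible on spheres. For merely bounded $\phi$, the leading term is still correct~\cite{BNR}. One is thus led to ask how the remainder depends on the smoothness of $\phi$, and how much smoothness the bound $O(\la^{d-1})$ really needs.

Two lines of earlier work bear on this question. The first treats general elliptic operators with irregular coefficients. For coefficients in $C^\al$, Miyazaki~\cite{Mi} reached the remainder $O(\la^{d-\al})$ in some, mainly one-dimensional, cases, and Zielinski~\cite{Z1,Z2} proved the bound $O(\la^{d-\beta})$ for all $\beta<\al$. The remainder $O(\la^{d-1})$ was obtained for coefficients with at least one derivative by Zielinski, Ivrii, Bronstein and Mikkelsen~\cite{Z3,Iv,BI,Mik}. To our knowledge, no bound for $R_\phi$ with an exponent $\beta>\al$ has been available for general $\phi\in C^\al$.

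The second line concerns Schr\"odinger operators. Huang and Sogge~\cite{HS} proved the bound $O(\la^{d-1})$ for potentials $q\in L_1$ whose negative part is in the Kato class; see \cite{FS,HZ} for pointwise versions. If $e^\phi$ is the ground state for a Kato class potential, then $\phi\in W^1_2\cap L_\infty$, so that here too one whole derivative is present. For potentials as singular as white noise, the leading term was found in~\cite{Mo,MZ}.

We show that for $d\ge3$ the correct exponent is twice the one known so far, and that surfaces obey a different law. Put $P:=\sqrt{-\Delta}$ and
\[
   \omega_\phi(\la):=\bigl\|\min\{1,P/\la\}\,\phi\bigr\|_{L_2}.
\]
For $0<\al<1$, the Besov space $B^\al:=B^\al_{2,\infty}(M)$ consists of those $\phi$ for which $\omega_\phi(\la)=O(\la^{-\al})$. Clearly $W_2^\al\subset B^\al$, and also $C^\al\subset B^\al$ because
\begin{equation}\label{eq:Kf}
   \omega_\phi(\la)\le\|\phi-f\|_{L_2}+\la^{-1}\|\nabla f\|_{L_2},\qquad f\in W^1_2 .
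\end{equation}
Finally, we set $\bT^d:=\bR^d/(2\pi\bZ)^d$ and
\[
   \al_2:=\tfrac34,\qquad \al_d:=\tfrac12\quad\text{for } d\ge3 .
\]

\begin{theorem}\label{thm:main}
Assume that $d\ge2$ and $0<\al<1$.
\begin{itemize}
\item[(a)] If $\al>\al_d$ and $\phi\in L_\infty\cap B^\al$, then $R_\phi(\la)=O(\la^{d-1})$.
\item[(b)] If $\al\le\al_d$ and $\phi\in L_\infty\cap B^\al$, then $R_\phi(\la)=O(\la^{d-\al/\al_d}\log^3\la)$.
\item[(c)] If $\al<\al_d$, then there is $\phi\in C^\al(\bT^d)$ for which the relation $R_\phi(\la)=O(\la^{d-\beta})$ fails for every $\beta>\al/\al_d$.
\end{itemize}
\end{theorem}

Parts (a) and (b) are special cases of an estimate that holds for all bounded weights.

\begin{theorem}\label{thm:quant}
Assume that $\phi\in L_\infty(M)$. Then, for all $\la\ge2$,
\[
 |R_\phi(\la)|\le C\la^{d-1}+C\la^d\cdot
 \begin{cases}
   \omega_\phi(\la)^2\log^2\la, & d\ge4,\\
   \omega_\phi(\la)^2\log^3\la, & d=3,\\
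   \bigl(\omega_\phi(\la)\log\la\bigr)^{4/3}, & d=2,
 \end{cases}
\]
where $C$ depends only on $M$ and on an upper bound for $\|\phi\|_\infty$.
\end{theorem}

Above the threshold, the finer theorems of Duistermaat--Guillemin~\cite{DG} and B\'erard~\cite{Be} also survive.

\begin{corollary}\label{cor:DG}
Assume that $\phi\in L_\infty\cap B^\al$ with $\al_d<\al<1$. If the periodic geodesics of $M$ have measure zero, then $R_\phi(\la)=o(\la^{d-1})$. If $M$ has non-positive curvature, then $R_\phi(\la)=O(\la^{d-1}/\log\la)$.
\end{corollary}

In terms of the formal potential~\eqref{eq:q}, the classical remainder persists for smoothness above $-3/2$ if $d\ge3$ and above $-5/4$ if $d=2$. We do not claim that the logarithms are optimal, and we do not decide whether $O(\la^{d-1})$ holds at $\al=\al_d$. The metric is smooth throughout.

The proof uses a factorised form of $T_\phi$ to split the perturbation into a part that is linear in $\phi$ and a rest that is quadratic. For Sturm--Liouville operators with singular potentials, such a splitting, with a rest twice as regular as the coefficient, was obtained by Hryniv and Mykytyuk~\cite{HM}. In dimension one the linear part gives the main correction to the eigenvalues. For $d\ge2$ it couples few pairs of eigenfunctions, and we exploit this through a Hilbert--Schmidt estimate.

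Some other ingredients also have predecessors. The Liouville substitution with a smoothed weight was used in inverse problems~\cite{PPU}, and our counting argument is a variant of the Birman--Schwinger principle inside the spectrum, cf.~\cite{Pu}. Quadratic bounds for the energy of a perturbed Fermi sea appear in~\cite{FLLS}. The example on $\bT^2$ rests on the singularity of the Lindhard response function at twice the Fermi momentum, which is well known in physics.

We proceed in the following order. Section~\ref{sec:red} reduces the problem to two finite sums. In Section~\ref{sec:ker} we describe the kernels of smoothed spectral projectors, and in Section~\ref{sec:lin} we use them to estimate the linear part. The upper bounds are derived in Section~\ref{sec:upper}. Section~\ref{sec:surf} proves Theorem~\ref{thm:main}(c) for $d=2$. The case $d\ge3$ follows from the inverse result of Section~\ref{sec:inv}. Appendix~\ref{sec:app} collects the standard facts that we quote.

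In what follows, $(e_j)$ is a real orthonormal basis of $L_2(M)$ with $Pe_j=\la_je_j$, and $r=r(x,y)$ is the Riemannian distance. The symbol $\|\cdot\|$ denotes the $L_2$-norm or the operator norm, and $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm. In Sections~\ref{sec:red}--\ref{sec:upper}, functions in the domains of forms are real, and the constants $C,c>0$ depend only on $M$ and on a bound for $\|\phi\|_\infty$.

\section{Reduction to a finite-dimensional problem}\label{sec:red}

We fix $\la\ge2$, write $\omega=\omega_\phi(\la)$, and put
\[
   \psi:=e^{\Delta/\la^2}\phi,\qquad \rho:=\phi-\psi,\qquad h:=|\rho|+\la^{-1}|\nabla\psi| .
\]
The heat semigroup satisfies $\|\psi\|_\infty\le\|\phi\|_\infty$ and $\|\nabla\psi\|_\infty\le C\la\|\phi\|_\infty$. Both $1-e^{-s^2}$ and $se^{-s^2}$ are at most $\min\{1,s\}$ for $s\ge0$. Hence
\begin{equation}\label{eq:h}
   \|h\|_\infty\le C,\qquad \|\rho\|\le\omega,\qquad \|\nabla\psi\|\le\la\omega,\qquad\|h\|\le2\omega .
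\end{equation}
The substitution $u=e^{-\psi}v$ turns $\int e^{2\phi}(|\nabla u|^2-\la^2u^2)$ into the factorised form
\[
   Q[v]:=\int e^{2\rho}\bigl(|\nabla v-v\nabla\psi|^2-\la^2v^2\bigr).
\]
By the variational principle, $N_\phi(\la)$ is the largest dimension of a subspace of $W_2^1$ on which $Q\le0$.

Let $\cE$ be the span of the $e_j$ with $\la_j\le A\la$, where $A\ge2$ will be chosen below. For $v=\sum v_je_j\in\cE$ we introduce the quadratic forms
\begin{align*}
   Q_0[v]&:=\sum(\la_j^2-\la^2)v_j^2, & W[v]&:=\sum|\la_j^2-\la^2|\,v_j^2,\\
   B[v]&:=\int\phi\,\Delta(v^2), & S[v]&:=\int h^2\bigl(|\nabla v|^2+\la^2v^2\bigr).
\end{align*}

\begin{lemma}\label{lem:split}
There are constants $A$ and $C_0$ such that, for all $v\in\cE$ and all $w\in W_2^1$ orthogonal to $\cE$,
\begin{itemize}
\item[(a)] $Q[v+w]\ge Q[v]-C_0S[v]$, with strict inequality if $w\neq0$;
\item[(b)] $|Q[v]-Q_0[v]-B[v]|\le\frac14W[v]+C_0S[v]$.
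\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $A\la\|w\|\le\|\nabla w\|$ and $|\nabla w-w\nabla\psi|^2\ge\frac12|\nabla w|^2-|\nabla\psi|^2w^2$. By~\eqref{eq:h},
\[
   Q[w]\ge 2c\|\nabla w\|^2-C\la^2\|w\|^2\ge c\|\nabla w\|^2
\]
once $A$ is large; we fix such an $A$. Since $\int(\nabla v\cdot\nabla w-\la^2vw)=0$ and $|e^{2\rho}-1|\le Ch$, the bilinear form of $Q$ satisfies
\[
   |Q(v,w)|\le C\int h\,(|\nabla v|+\la|v|)(|\nabla w|+\la|w|)\le CS[v]^{1/2}\|\nabla w\| .
\]
Therefore $Q[v+w]\ge Q[v]-CS[v]+\frac c2\|\nabla w\|^2$.

(b) Expanding $e^{2\rho}=1+2\rho+O(\rho^2)$, we get
\[
   Q[v]=Q_0[v]+2\int\rho\,(|\nabla v|^2-\la^2v^2)-\int\nabla\psi\cdot\nabla(v^2)+O(S[v]).
\]
Now $2|\nabla v|^2=\Delta(v^2)+2vP^2v$ and $B[v]=\int\rho\,\Delta(v^2)-\int\nabla\psi\cdot\nabla(v^2)$, so that
\[
   Q[v]=Q_0[v]+B[v]+2\int\rho v\,(P^2-\la^2)v+O(S[v]).
\]
On $\cE$ we have $\|(P^2-\la^2)v\|\le A\la W[v]^{1/2}$. The third term is thus at most $2A\la\|\rho v\|W[v]^{1/2}\le\frac14W[v]+4A^2S[v]$ in modulus.
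\end{proof}

For $0<\ka\le\la$ we put
\[
   D_j:=|\la_j^2-\la^2|+\ka\la,\qquad B_{ij}:=\int\phi\,\Delta(e_ie_j),
\]
and
\[
   X_\ka:=\sum_{\la_i,\la_j\le A\la}\frac{B_{ij}^2}{D_iD_j},\qquad
   Y_\ka:=\sum_{\la_j\le A\la}\frac{S[e_j]}{D_j}.
\]

\begin{proposition}\label{pro:count}
For every $\ka\in(0,\la]$,
\[
   |N_\phi(\la)-N_0(\la)|\le\#\{j:|\la_j-\la|\le\ka\}+C(X_\ka+Y_\ka).
\]
\end{proposition}

\begin{proof}
Endow $\cE$ with the Hilbert norm given by $D[v]:=\sum D_jv_j^2$. The operator of the form $B$ then has squared Hilbert--Schmidt norm $X_\ka$, and that of $S$ is non-negative with trace $Y_\ka$. By the spectral theorem, $|B|\le D/16$ on a subspace of codimension at most $256X_\ka$, and $2C_0S\le D/16$ on a subspace of codimension at most $32C_0Y_\ka$. Moreover, $D\le2W$ on the span of those $e_j$ for which $|\la_j-\la|>\ka$.

Let $\cF\subset\cE$ be the intersection of these three subspaces, and let $p$ be its codimension in $\cE$. On $\cF$ we have $|B|+2C_0S\le W/4$. Lemma~\ref{lem:split} gives, for $v\in\cF$ and $w\perp\cE$,
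\[
   Q[v]\le Q_0[v]+\tfrac12W[v],\qquad Q[v+w]\ge Q_0[v]-\tfrac12W[v],
\]
the second inequality being strict if $w\ne0$.

If $v\in\cF$ involves only $e_j$ with $\la_j\le\la$, then $Q_0[v]=-W[v]$ and $Q[v]\le0$. Hence $N_\phi(\la)\ge N_0(\la)-p$. If $v\in\cF$ involves only $e_j$ with $\la_j>\la$, then $Q_0[v]=W[v]$, and $Q[v+w]>0$ unless $v=w=0$. These sums $v+w$ fill a subspace of $W_2^1$ of codimension at most $N_0(\la)+p$. Hence $N_\phi(\la)\le N_0(\la)+p$.
\end{proof}

\section{Representation of the spectral kernels}\label{sec:ker}

Derivatives $\partial^\gamma$ on $M\times M$ are taken in a fixed finite atlas. We fix a large integer $n=n(d)$ and call $b(x,y)$ an \emph{amplitude} if
\[
   |\partial^\gamma b|\le Cr^{-|\gamma|},\qquad |\gamma|\le n,
\]
uniformly in all parameters. Four derivatives will be lost in Section~\ref{sec:lin}, and $n$ is taken so large that Lemma~\ref{lem:osc} still applies afterwards. Near the diagonal, $|\partial^\gamma r|\le Cr^{1-|\gamma|}$.

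Let $\delta>0$ be so small that \eqref{eq:had} and Lemma~\ref{lem:osc} hold. We choose an even Schwartz function $\chi\ge0$ such that $\chi\ge1$ on $[-1,1]$ and $\widehat\chi$ is supported in $[-\delta,\delta]$. For $1\le\ka\le\la$ and $s\in[\la/2,2\la]$ we put
\[
   F_s(\tau):=\chi\Bigl(\frac{\tau-s}\ka\Bigr)+\chi\Bigl(\frac{\tau+s}\ka\Bigr),\qquad
   K_s(x,y):=\sum_jF_s(\la_j)e_j(x)e_j(y).
\]
The following consequence of the Hadamard parametrix is of a standard type. We include the proof because uniformity in $\ka$ is needed.

\begin{lemma}\label{lem:ker}
The kernel $K_s$ vanishes for $r>\delta/\ka$ and satisfies $|\partial^\gamma K_s|\le C_\gamma\ka\la^{d-1+|\gamma|}$. For $r\ge1/\la$ it has the form
\begin{equation}\label{eq:Ks}
   K_s=\ka\,(\la/r)^{(d-1)/2}\bigl(e^{isr}b_++e^{-isr}b_-\bigr)
\end{equation}
with amplitudes $b_\pm$ supported in $r\le2\delta/\ka$.
\end{lemma}

\begin{proof}
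The derivative bounds follow from~\eqref{eq:xu} and the Cauchy--Schwarz inequality. Next,
\[
   F_s(P)=\frac\ka\pi\int\widehat\chi(\ka t)\cos(st)\cos(tP)\,dt,
\]
so the support property follows from finite propagation speed. It remains to prove \eqref{eq:Ks} for $1/\la\le r\le2\delta/\ka$, since $b_\pm$ can then be multiplied by a cut-off function of $\ka r$.

We insert~\eqref{eq:had} into the last integral. After $n$ integrations by parts in $t$, the contribution of the remainder and its first $n$ derivatives are $O((\ka/\la)^n)=O((\la r)^{-n})$. This contribution can be included in $b_+$, because each derivative of $e^{-isr}$ costs at most $C\la$.

By~\eqref{eq:sph}, the other terms are smooth functions of $(x,y)$ times
\begin{equation}\label{eq:terms}
   e^{\pm isr}\int_0^\infty F_{s,\nu}(\tau)\,e^{\pm i(\tau-s)r}\,m_\pm(\tau r)\,\tau^{d-1}d\tau,
\end{equation}
where $F_{s,\nu}:=(-\frac1{2\tau}\partial_\tau)^\nu F_s$. All derivatives of $F_s$ are $O((1+|\tau-s|/\ka)^{-l})$ for $\tau\ge0$ and every $l$. The operation $f\mapsto f'/\tau$ on even functions preserves this property; for $\tau\le1$ one uses $f'(\tau)/\tau=\int_0^1f''(u\tau)\,du$. Thus $F_{s,\nu}$ obeys the same bounds.

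Since $|m_\pm(\tau r)|\le C(\tau r)^{-(d-1)/2}$, the integral in~\eqref{eq:terms} is $O(\ka(\la/r)^{(d-1)/2})$. Each differentiation of it in $r$ produces a factor of size $C/r$ or $|\tau-s|\le Cr^{-1}|\tau-s|/\ka$. The factor $|\tau-s|/\ka$ is absorbed by the decay of $F_{s,\nu}$. This gives~\eqref{eq:Ks}.
\end{proof}

\section{Size of the linear term}\label{sec:lin}

The dimension enters through the quantity
\[
   \Lambda_\ka:=\begin{cases}1,&d\ge4,\\ \log\la,&d=3,\\ (\la/\ka)^{1/2},&d=2.\end{cases}
\]

\begin{proposition}\label{pro:win}
Assume that $1\le\ka\le\la$ and $s,t\in[\la/2,2\la]$. Then
\[
   \sum_{|\la_i-s|\le\ka}\ \sum_{|\la_j-t|\le\ka}B_{ij}^2\le C\ka^2\la^{d+2}\Lambda_\ka\,\omega^2 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Put $K(x,y):=K_s(x,y)K_t(x,y)$. We have
\[
   B_{ij}=\int\rho\,\Delta(e_ie_j)-\int\nabla\psi\cdot\nabla(e_ie_j).
\]
The sum in question is at most $\sum_{i,j}F_s(\la_i)F_t(\la_j)B_{ij}^2$, and hence at most
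\[
   2\iint\rho(x)\rho(y)\,\Delta_x\Delta_yK
   +2\iint(\nabla\psi(x)\cdot\nabla_x)(\nabla\psi(y)\cdot\nabla_y)K .
\]
In view of~\eqref{eq:h}, it suffices to prove the following claim: for $k=2$ and $k=4$, the integral operators whose kernels are derivatives of $K$ of order at most $k$ have norm at most $C\ka^2\la^{d-2+k}\Lambda_\ka$.

\textbf{Step 2.} Using a smooth dyadic partition of unity, we split such a kernel into a piece supported in $r\le2/\la$ and pieces supported in $a/2\le r\le2a$. Here $a=2^l/\la$, $l\ge1$, and $a\le2\delta/\ka$. By Lemma~\ref{lem:ker}, the first piece is $O(\ka^2\la^{2d-2+k})$. Schur's test bounds its norm by $C\ka^2\la^{d-2+k}$.

By~\eqref{eq:Ks}, the piece at scale $a$ is a sum of four kernels
\[
   \ka^2(\la/a)^{d-1}(|\mu|+a^{-1})^k\,e^{i\mu r}b,\qquad\mu=\pm s\pm t,
\]
where $b$ is an amplitude supported in $a/2\le r\le 2a$. Since $|\mu|+a^{-1}\le5\la$ and $k\ge2$, Lemma~\ref{lem:osc} bounds the norm of each by
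\begin{equation}\label{eq:piece}
   C\ka^2\la^{d-3+k}\,a^{-1}(1+|\mu|a)^{(5-d)/2}.
\end{equation}

\textbf{Step 3.} It remains to sum $a^{-1}(1+|\mu|a)^{(5-d)/2}$ over $a$. The terms with $|\mu|a\le1$ give at most $C\sum a^{-1}\le C\la$. The other terms are comparable to $|\mu|(|\mu|a)^{(3-d)/2}$. Their sum is at most $C\la$ if $d\ge4$, at most $C\la\log\la$ if $d=3$, and at most $C|\mu|^{3/2}\ka^{-1/2}$ if $d=2$. In all cases the total is at most $C\la\Lambda_\ka$, and the claim follows from~\eqref{eq:piece}.
\end{proof}

\begin{corollary}\label{cor:XY}
If $1\le\ka\le\la$, then $X_\ka+Y_\ka\le C\la^d\omega^2\Lambda_\ka\log^2\la$.
\end{corollary}

\begin{proof}
We have $D_j\ge\la(|\la_j-\la|+\ka)$. By \eqref{eq:xu} and~\eqref{eq:h},
\[
   Y_\ka\le C\|h\|^2\sum_{0\le k\le A\la}\frac{\la^{d+1}}{\la(|k-\la|+1)}\le C\la^d\omega^2\log\la .
\]
To treat $X_\ka$, we first write
\[
  B_{ij}=\int\rho\bigl(2\nabla e_i\cdot\nabla e_j-(\la_i^2+\la_j^2)e_ie_j\bigr)-\int\nabla\psi\cdot(e_i\nabla e_j+e_j\nabla e_i).
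\]
Bessel's inequality for the orthonormal systems $(e_i)$ and $(\nabla e_i/\la_i)_{\la_i>0}$ gives
\[
   \sum_{\la_i\le A\la}B_{ij}^2\le C\la^2S[e_j],\qquad\la_j\le A\la .
\]
If $\la_i\notin[\la/2,2\la]$, then $D_i\ge\frac34\la^2$. Hence the pairs in which $\la_i$ or $\la_j$ lies outside $[\la/2,2\la]$ contribute at most $CY_\ka$ to $X_\ka$.

We cover $[\la/2,2\la]$ by the intervals of radius $\ka$ centred at its points of the form $\la+k\ka$, $k\in\bZ$. On the $k$-th interval, $D_j\ge\ka\la\max\{1,|k|\}$. By Proposition~\ref{pro:win}, the remaining pairs contribute at most
\[
   C\sum_{|k|,|l|\le\la}\frac{\ka^2\la^{d+2}\Lambda_\ka\omega^2}{\ka^2\la^2(1+|k|)(1+|l|)}\le C\la^d\omega^2\Lambda_\ka\log^2\la .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:quant} and Corollary~\ref{cor:DG}}\label{sec:upper}

Recall that $R_0(\la)=O(\la^{d-1})$. Proposition~\ref{pro:count} and Corollary~\ref{cor:XY} give
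\begin{equation}\label{eq:master}
   |R_\phi(\la)|\le C\ka\la^{d-1}+C\la^d\omega^2\Lambda_\ka\log^2\la,\qquad1\le\ka\le\la .
\end{equation}
For $d\ge3$ we take $\ka=1$. For $d=2$ and $\omega\log\la\le1$ we take
\[
   \ka=\max\{1,\la(\omega\log\la)^{4/3}\}.
\]
Then $\omega^2\log^2\la\le(\ka/\la)^{3/2}$, so the right-hand side of~\eqref{eq:master} is at most $C\ka\la$, as required. For $d=2$ and $\omega\log\la>1$ it is enough to note that $N_\phi(\la)\le N_0(e^{2\|\phi\|_\infty}\la)\le C\la^2$ by the variational principle.

This proves Theorem~\ref{thm:quant}. Inserting $\omega=O(\la^{-\al})$, we obtain parts (a) and (b) of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:DG}]
For $\ka\le1$, the definition of $D_j$ gives $X_\ka+Y_\ka\le\ka^{-2}(X_1+Y_1)$. By Corollary~\ref{cor:XY},
\[
   X_1+Y_1=O(\la^{d-1-2(\al-\al_d)}\log^3\la).
\]
Take $\ka=\la^{-\sigma}$ with $0<3\sigma<2(\al-\al_d)$. Proposition~\ref{pro:count} then yields
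\begin{align*}
   |N_\phi(\la)-N_0(\la)|&\le N_0(\la+\ka)-N_0(\la-2\ka)+O(\la^{d-1-\sigma})\\
   &=R_0(\la+\ka)-R_0(\la-2\ka)+O(\la^{d-1-\sigma}).
\end{align*}
Both assertions now follow from the case $\phi=0$, which is proved in \cite{DG} and~\cite{Be}.
\end{proof}

\section{Sharpness on surfaces}\label{sec:surf}

In this section $M=\bT^2$ and $0<\al<3/4$. Let $c^\al$ be the closure of the real smooth functions in $C^\al(\bT^2)$. Theorem~\ref{thm:main}(c) for $d=2$ follows by applying Baire's theorem and the next result to a sequence $\beta\downarrow4\al/3$.

\begin{theorem}\label{thm:surf}
Assume that $4\al/3<\beta<1$. Then the set of $\phi\in c^\al$ with $R_\phi(\la)=O(\la^{2-\beta})$ is meagre in $c^\al$.
\end{theorem}

\begin{proof}
This set is the union of the sets
\[
   \Phi_L:=\{\phi\in c^\al:|R_\phi(\mu)|\le L\mu^{2-\beta}\text{ for all }\mu\ge1\},\qquad L=1,2,\dots
\]
They are closed, because the eigenvalues of $T_\phi$ are continuous under uniform convergence of $\phi$ and $N_\phi$ is right-continuous. Suppose that some $\Phi_L$ contains a ball. We may take its centre $\phi_0$ smooth. Constants below may depend on $\phi_0$ and $L$, but not on the large parameter $\la$.

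\textbf{Step 1: the perturbation.} Choose $\gamma\in(\al,3\beta/4)$, and then $b\in(0,4\gamma/3)$ so close to $4\gamma/3$ that $2\gamma-b/2<\beta$. Note that $b<1$. We put
\[
   \eps:=\la^{-\gamma},\quad\eta:=\la^{-b},\quad\ka:=\eta\la,\quad z:=\la^2+i\ka\la,
\]
and $\Theta:=\{\theta\in\bZ^2:\bigl||\theta|-2\la\bigr|\le\ka/10\}$. Since $\ka\to\infty$, we have $\#\Theta\asymp\ka\la$. Define
\[
   f(x):=\eps\,(\#\Theta)^{-1/2}\sum_{\theta\in\Theta}s_\theta e^{i\theta\cdot x},\qquad V:=\Delta f=\sum_{\theta\in\Theta}V_\theta e^{i\theta\cdot x},
\]
where the $s_\theta=s_{-\theta}$ are random signs, independent for different pairs $\pm\theta$. Then $|V_\theta|^2\asymp\la^4\eps^2/\#\Theta$.

By~\eqref{eq:SZ}, with probability at least $3/4$ we have $\|f\|_\infty\le C\eps\sqrt{\log\la}$. In that event Bernstein's inequality gives
\begin{equation}\label{eq:f}
   \la^{-\al}\|f\|_{C^\al}+\la^{-1}\|\nabla f\|_\infty+\la^{-2}\|V\|_\infty\le C\eps\sqrt{\log\la}.
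\end{equation}
In particular, $\phi:=\phi_0+f\in\Phi_L$ for large $\la$.

\textbf{Step 2: two norm estimates.} Put $m(\xi):=\bigl||\xi|^2-z\bigr|^{-1/2}$, and denote the corresponding Fourier multiplier by $m$ as well. We have
\begin{equation}\label{eq:m}
   m(\xi)^2\le(\ka\la)^{-1},\qquad|\xi|\,m(\xi)^2\le C/\ka .
\end{equation}
Thus $m$ varies by a bounded factor on unit squares, and lattice sums can be estimated by integrals. We claim that
\begin{equation}\label{eq:var}
   \sum_{\theta\in\Theta}|V_\theta|^2m(\xi+\theta)^2\le C\la^2\eps^2\eta^{-1/2},\qquad\xi\in\bZ^2 .
\end{equation}
If $|\xi|<\la/2$, then $m(\xi+\theta)^2\le C\la^{-2}$, and \eqref{eq:var} is clear. Otherwise, on each circle $|\theta|=\text{const}$ of the annulus we have $|\xi+\theta|^2-\la^2=p+p'\cos\vartheta$ with $p'\ge\la^2$. The set of angles where $|p+p'\cos\vartheta|\le y$ has measure at most $C(y/p')^{1/2}$. Summation over dyadic $y\ge\ka\la$ shows that the angular mean of $m(\xi+\theta)^2$ is at most $C(p'\ka\la)^{-1/2}\le C\la^{-2}\eta^{-1/2}$. This proves~\eqref{eq:var}.

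Consider the operator $\mathsf K:=mVm$. We have $\sum_{|\xi|\le10\la}m(\xi)^2\le C\log\la$, and $m(\xi)^2m(\xi+\theta)^2\le C|\xi|^{-4}$ for $|\xi|>10\la$. Hence \eqref{eq:var} gives
\begin{equation}\label{eq:HS}
   \|\mathsf K\|_{\rm HS}^2=\sum_{\xi,\theta}|V_\theta|^2m(\xi)^2m(\xi+\theta)^2\le C\la^2\eps^2\eta^{-1/2}\log\la .
\end{equation}

Let $\Pi$ be the projector onto the frequencies $|\xi|\le10\la$. Then $\Pi\mathsf K\Pi=\sum s_\theta A_\theta$, where the sum runs over the pairs $\pm\theta$ and
\[
   A_\theta=Z_\theta+Z_\theta^*,\qquad Z_\theta=-|V_\theta|\,\Pi me^{i\theta\cdot x}m\Pi .
\]
We have $A_\theta^2\le2Z_\theta Z_\theta^*+2Z_\theta^*Z_\theta$, and the right-hand side is diagonal in the Fourier basis. By \eqref{eq:m} and \eqref{eq:var}, $\|\sum A_\theta^2\|\le C\eps^2\eta^{-3/2}$. So \eqref{eq:tropp} shows that, with probability at least $3/4$,
\[
   \|\Pi\mathsf K\Pi\|\le C\eps\eta^{-3/4}\sqrt{\log\la}.
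\]
We fix signs for which both this bound and \eqref{eq:f} hold. The operator $\mathsf K-\Pi\mathsf K\Pi$ involves only frequencies greater than $7\la$, so its norm is at most $C\la^{-2}\|V\|_\infty$. Since $b<4\gamma/3$, we conclude that
\begin{equation}\label{eq:op}
   \|\mathsf K\|\le C\la^{-c}\qquad\text{for some }c>0 .
\end{equation}

\textbf{Step 3: a lower bound for a trace.} Put $H:=-\Delta+V$ and $G:=(-\Delta-z)^{-1}$. Then $G=mUm$ with a unitary multiplier $U$, and
\[
   (H-z)^{-1}-G=\sum_{k\ge1}(-1)^km(U\mathsf K)^kUm .
\]
The term $k=1$ equals $-GVG$. It is of trace class, and its trace is zero because $V$ has mean zero. By \eqref{eq:m}, \eqref{eq:HS} and \eqref{eq:op}, the terms with $k\ge3$ have total trace norm at most
\[
   C(\ka\la)^{-1}\|\mathsf K\|\,\|\mathsf K\|_{\rm HS}^2=o(\eps^2\eta^{-3/2}).
\]
The trace of the term $k=2$ is
\[
   \sum_{\theta\in\Theta}|V_\theta|^2\sum_{\xi\in\bZ^2}g_\theta(\xi),\qquad g_\theta(\xi):=(|\xi|^2-z)^{-2}(|\xi+\theta|^2-z)^{-1}.
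\]
By~\eqref{eq:m}, $|\nabla g_\theta(\xi)|\le C\ka^{-1}(\ka\la)^{-1}m(\xi)^2m(\xi+\theta)^2$. Replacing the sum over $\xi$ by the integral therefore causes a total error of at most $C\ka^{-1}(\ka\la)^{-1}\|\mathsf K\|^2_{\rm HS}=o(\eps^2\eta^{-3/2})$.

To compute the integral, we use the identity
\[
   \frac1{p^2p'}=2\int_0^1\frac{(1-u)\,du}{((1-u)p+up')^3}
\]
and the symmetry $u\mapsto1-u$. With $w:=z-|\theta|^2/4$ we obtain
\begin{align*}
   \int_{\bR^2}g_\theta\,d\xi&=\frac\pi2\int_0^1\frac{du}{(u(1-u)|\theta|^2-z)^2}\\
   &=\frac\pi2\int_{-1/2}^{1/2}\frac{dy}{(y^2|\theta|^2+w)^2}
   =\frac{\pi^2}{4|\theta|\,w^{3/2}}+O(\la^{-4}).
\end{align*}
For $\theta\in\Theta$ we have $\operatorname{Im}w=\ka\la$ and $|\operatorname{Re}w|\le0.15\,\ka\la$. Thus the numbers $w^{-3/2}$ lie in a fixed sector of opening less than $1/2$ and have modulus comparable to $\la^{-3}\eta^{-3/2}$. Summing over $\theta$, we find that, for large $\la$,
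\begin{equation}\label{eq:low}
   \bigl|\tr\bigl((H-z)^{-1}-G\bigr)\bigr|\ge c\,\eps^2\eta^{-3/2}.
\end{equation}

\textbf{Step 4: an upper bound for the same trace.} By~\eqref{eq:q}, the operator $T_\phi$ is unitarily equivalent to $H+\Delta\phi_0+|\nabla\phi|^2$. In view of~\eqref{eq:f}, the eigenvalues of $H$ and $T_\phi$ differ by at most
\[
   \Xi:=C(1+\la^2\eps^2\log\la).
\]
Let $\nu(E)$ be the number of eigenvalues of $H$ in $(-\infty,E]$ minus that of $-\Delta$. Since $\phi\in\Phi_L$ and $\beta<1$, we have
\[
   |\nu(E)|\le C\bigl(\Xi+(1+|E|)^{1-\beta/2}\bigr),\qquad E\in\bR .
\]
The Lifshits--Krein trace formula \cite[Ch.~8]{Ya} gives
\[
   \bigl|\tr\bigl((H-z)^{-1}-G\bigr)\bigr|=\Bigl|\int_\bR\frac{\nu(E)\,dE}{(E-z)^2}\Bigr|\le C\,\frac{\Xi+\la^{2-\beta}}{\ka\la}.
\]
Together with~\eqref{eq:low}, this yields
\[
   \la^{-2\gamma+b/2}=\eps^2\eta^{-1/2}\le C(\la^{-2\gamma}\log\la+\la^{-\beta}).
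\]
This is false for large $\la$, because $b>0$ and $2\gamma-b/2<\beta$. Hence every $\Phi_L$ is nowhere dense.
\end{proof}

\section{Application to the inverse problem for layered weights}\label{sec:inv}

We now take $M=\bT^1\times M'$, where $M'$ is a closed manifold of dimension $d-1$, and call $\phi$ \emph{layered} if it depends only on $x_1\in\bT^1$. For such weights a small remainder forces smoothness.

\begin{theorem}\label{thm:inv}
Assume that $\phi\in L_\infty$ is layered and that $R_\phi(\la)=O(\la^{d-\beta})$ for some $\beta\in(0,1)$. Then $\phi\in B^{\beta/2}$.
\end{theorem}

\begin{proof}
Let $L_\phi u=-e^{-2\phi}(e^{2\phi}u')'$ act on $\bT^1$. The variables separate, so that
\[
   \tr e^{-tT_\phi}=\tr e^{-tL_\phi}\cdot\tr e^{t\Delta_{M'}}.
\]
By assumption, $\tr e^{-tT_\phi}-\tr e^{-tT_0}=O(t^{(\beta-d)/2})$ as $t\to0$. Also $\tr e^{t\Delta_{M'}}\ge ct^{(1-d)/2}$. Hence $\tr e^{-tL_\phi}-\tr e^{-tL_0}=O(t^{(\beta-1)/2})$ as $t\to0$. This difference is bounded for $t\ge1$, and the Laplace transform gives
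\begin{equation}\label{eq:res}
   \tr(L_\phi+k^2)^{-1}-\tr(L_0+k^2)^{-1}=O(k^{-1-\beta}),\qquad k\to\infty .
\end{equation}

For $k>0$, the equation $L_\phi u=-k^2u$ is the system
\[
   u'=e^{-2\phi}y,\qquad y'=k^2e^{2\phi}u .
\]
Its monodromy matrix has positive entries and determinant $1$. So there is a solution with $u,y>0$ and Floquet multiplier $e^{\ell(k)}>1$, and the Hill discriminant equals $2\cosh\ell(k)$.

Define a periodic Lipschitz function $\sigma$ by $y/u=ke^{2\sigma}$. Then $u'/u=ke^{-2(\phi-\sigma)}$ and $y'/y=ke^{2(\phi-\sigma)}$. Subtracting and adding these relations, we get the Riccati equation
\begin{equation}\label{eq:ric}
   \sigma'=k\sinh2(\phi-\sigma)
\end{equation}
and the formula
\begin{equation}\label{eq:ell}
   \ell(k)-2\pi k=k\int_0^{2\pi}\bigl(\cosh2(\phi-\sigma)-1\bigr)\ge2k\|\phi-\sigma\|^2 .
\end{equation}
By~\eqref{eq:ric}, $|\sigma|$ strictly decreases wherever it exceeds $\|\phi\|_\infty$. Being periodic, it never does so. Thus $|\sigma'|\le Ck|\phi-\sigma|$, and \eqref{eq:Kf} and \eqref{eq:ell} give
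\begin{equation}\label{eq:om}
   \omega_\phi(k)^2\le C\,\frac{\ell(k)-2\pi k}{k}.
\end{equation}

The discriminant minus $2$ is an entire function of the spectral parameter of order at most $1/2$. Its zeros are the eigenvalues of $L_\phi$, counted with multiplicity; see~\cite{BES}. By Hadamard's factorisation theorem,
\[
   \frac d{dk}\log\bigl(2\cosh\ell(k)-2\bigr)=2k\tr(L_\phi+k^2)^{-1}.
\]
For $\phi=0$ we have $\ell(k)=2\pi k$. Integrating~\eqref{eq:res}, we find that
\[
   \log\bigl(2\cosh\ell(k)-2\bigr)-\log\bigl(2\cosh2\pi k-2\bigr)=O(k^{1-\beta}).
\]
The function $\log(2\cosh\ell-2)$ has derivative $\coth(\ell/2)\ge1$. Hence $\ell(k)-2\pi k=O(k^{1-\beta})$, and \eqref{eq:om} gives $\omega_\phi(k)=O(k^{-\beta/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c) for $d\ge3$]
For $\al<1/2$, the Weierstrass function
\[
   \phi(x)=\sum_{j\ge1}2^{-j\al}\cos(2^jx_1)
\]
belongs to $C^\al(\bT^d)$ and satisfies $\omega_\phi(2^j)\ge c2^{-j\al}$. By Theorem~\ref{thm:inv}, the bound $R_\phi(\la)=O(\la^{d-\beta})$ fails for every $\beta\in(2\al,1)$, and therefore for every $\beta>2\al$.
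\end{proof}

Since $W_2^\al\subset B^\al\subset W_2^s$ for $s<\al<1$, Theorems~\ref{thm:main} and~\ref{thm:inv} determine the exponent for each individual layered weight.

\begin{corollary}
Assume that $d\ge3$ and that $\phi\in L_\infty$ is layered, and put $s(\phi):=\sup\{s\ge0:\phi\in W_2^s\}$. Then
\[
   \sup\{\beta\in[0,1]:R_\phi(\la)=O(\la^{d-\beta})\}=\min\{1,2s(\phi)\}.
\]
In particular, the spectrum of $T_\phi$ determines $\min\{s(\phi),1/2\}$.
\end{corollary}

\appendix
\section{Standard facts}\label{sec:app}

The spectral function of $M$ satisfies, for every multi-index $\gamma$ and uniformly in $x\in M$ and $k\ge0$,
\begin{equation}\label{eq:xu}
   \sum_{k\le\la_j\le k+1}|\partial^\gamma e_j(x)|^2\le C_\gamma(1+k)^{d-1+2|\gamma|};
\end{equation}
see \cite{Ho1} for $\gamma=0$ and \cite{Xu} in general.

The Hadamard parametrix \cite[Chs.~2 and~3]{So1} provides, for small $\delta$ and any $n$, an integer $J$ and smooth functions $u_\nu(x,y)$ such that, for $|t|\le\delta$ and $r\le4\delta$,
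\begin{multline}\label{eq:had}
   \cos(tP)(x,y)=\sum_{\nu=0}^Ju_\nu(x,y)\int_{\bR^d}e^{ir\xi_1}\Bigl[\Bigl(-\frac1{2\tau}\partial_\tau\Bigr)^\nu\cos t\tau\Bigr]_{\tau=|\xi|}d\xi\\+\mathscr R(t,x,y),
\end{multline}
where $\mathscr R$ is of class $C^{2n}$. In polar coordinates we use the formula \cite[\S1.2]{So2}
\begin{equation}\label{eq:sph}
\begin{gathered}
   \int_{S^{d-1}}e^{iy\xi_1}dS(\xi)=e^{iy}m_+(y)+e^{-iy}m_-(y),\\
   |m_\pm^{(l)}(y)|\le C_l(1+y)^{-(d-1)/2-l},\qquad y\ge0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:osc}
Assume that $\delta$ is small, $0<a\le2\delta$, $\mu\in\bR$, and that $b$ is an amplitude supported in $a/2\le r\le2a$. Then the operator with kernel $e^{i\mu r}b$ has norm at most $Ca^d(1+|\mu|a)^{-(d-1)/2}$ in $L_2(M)$.
\end{lemma}

\begin{proof}
H\"ormander's theorem (\cite{Ho2}, \cite[Theorem~2.1.1]{So2}) states that a compactly supported kernel $e^{i\mu\Phi(x,y)}b(x,y)$ on $\bR^k\times\bR^k$, with $\Phi$ real and $\det\partial_x\partial_y\Phi\ne0$, defines an operator of norm $O((1+|\mu|)^{-k/2})$. The constant depends only on the support, on a lower bound for the modulus of the determinant, and on bounds for finitely many derivatives of $\Phi$ and $b$.

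Cover $M$ by balls of radius $a$ with bounded overlap. Each ball interacts with boundedly many others, so it suffices to treat $x$ in one ball. We use normal coordinates at its centre, dilated by $1/a$; this produces the factor $a^d$. The phase becomes $\mu a\Phi$, where $\Phi$ is uniformly close to $|x-y|$, together with its derivatives, on the support of $b$. The mixed Hessian of $|x-y|$ has rank $d-1$. After a finite partition of unity, we freeze one coordinate of $x$ and one of $y$, apply the theorem with $k=d-1$, and integrate in the frozen coordinates.
\end{proof}

Finally, let $s_j$ be independent random signs. The Salem--Zygmund inequality \cite[Ch.~6]{Ka} states that, for trigonometric polynomials $f_j$ on $\bT^2$ of degree at most $p\ge2$,
\begin{equation}\label{eq:SZ}
   \Bigl\|\sum s_jf_j\Bigr\|_\infty\le C\Bigl(\log p\sum\|f_j\|_\infty^2\Bigr)^{1/2}
\end{equation}
with probability at least $3/4$. For Hermitian $p\times p$ matrices $A_j$, one has by \cite[Theorem~4.1]{Tr}
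\begin{equation}\label{eq:tropp}
   \operatorname{Prob}\Bigl\{\Bigl\|\sum s_jA_j\Bigr\|\ge t\Bigr\}\le2p\,\exp\Bigl(-\frac{t^2}{2\|\sum A_j^2\|}\Bigr).
\end{equation}

\end{document}
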